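\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\G}{\mathcal G}
\newcommand{\J}{\mathcal J}
\newcommand{\N}{\mathcal N}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\coker}{coker}

\newtheorem*{Problem}{Moduli Problem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remark*}{Remark}

\begin{document}

\title[Moduli spaces of normal surface singularities]{Moduli spaces of normal surface singularities with a volume form}
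\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Because of jump phenomena, the normal surface singularities with a given resolution graph have in general no moduli space. We show that they acquire one when equipped with a volume form. For every graph which is not log canonical, fixing the index and one further integer yields a quasi-projective, hence separated, coarse moduli space (Theorem \ref{main}). For Gorenstein singularities with rational exceptional curves, this amounts to fixing the geometric genus (Theorem \ref{gor}). For a rational graph with no integral discrepancy at a node, nothing need be fixed: the moduli space is an irreducible affine variety, whose dimension is the second plurigenus (Theorem \ref{rat}). The number of equisingular moduli of a singularity is then the codimension of its analytic type in this variety (Theorem \ref{leaf}).
\end{abstract}
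\maketitle

\section{Introduction}
The theory of equisingular deformations of H. Laufer \cite{lauf} and J. Wahl \cite{wes} is the local part of the following question about complex normal surface singularities:

\begin{Problem} Given a resolution graph $\Gamma$, parametrize the singularities with graph $\Gamma$ by the points of an algebraic variety.
\end{Problem}

Let $(X,E)\rightarrow (V,0)$ be the minimal good resolution, and $S_X$ the bundle of vector fields logarithmic along $E$. When $V$ is rational, its number of equisingular moduli is $h^1(S_X)$. Wahl \cite{wnum} computed this number for sufficiently negative graphs, as evidence for his Rational Conjecture: one has
$$h^1(S_X)\leq h^1(-(K_X+E)),$$
and equality characterizes the weighted homogeneous case. The conjecture is now a theorem of Beke--Park--Shin--Stipsicz \cite{bpss} and of Park--Shin \cite{ps}, who treat all $\Q$-Gorenstein singularities.

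These results concern tangent spaces. Globally, the Problem as stated has no solution. For instance, the surfaces
$$V_a:\ x^2+y^3+z^7+ayz^5=0$$
form an equisingular family, in which all $V_a$ with $a\neq 0$ are isomorphic to one another but not to $V_0$. In this paper we solve the Problem, for all graphs outside the classical log canonical list, by remembering one more piece of structure.

A \emph{volume form of index $m$} on a $\Q$-Gorenstein singularity of index $m$ is a generator $\omega$ of $\OO_V(mK_V)$. More generally, we allow logarithmic poles along a reduced curve $C\subset V$, so that $\omega$ generates $\OO_V(m(K_V+C))$. \emph{Every} normal surface singularity underlies such a triple $(V,C,\omega)$ with $m=1$: take the inverse of a general section of $\OO_V(-K_V)$, i.e., of a general Poisson structure. The branches of $C$ are recorded by arrows in $\Gamma$. Our one analytic invariant is
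$$\nu=h^1(-(K_X+E+C))+q,$$
where $q$ is the dimension of the space of volume-preserving vector fields modulo the Hamiltonian ones. It does not depend on $\omega$. Write $g_i$ and $t_i$ for the genus and valence of an exceptional curve, and call the curve a \emph{star} if $2g_i+t_i>2$.

\begin{theorem*}[\ref{main}] Fix a graph $\Gamma$ which is not log canonical, and integers $m$ and $\nu$. The triples $(V,C,\omega)$ with these invariants have a coarse moduli space $M$, which is a quasi-projective variety. It is quasi-affine over $(\prod M_{g_i,t_i})/\Aut\Gamma$, the product being taken over the stars.
\end{theorem*}

(Varieties may be reducible; singularities are taken up to formal isomorphism, and families over reduced bases.) In particular, within these invariants a family has at most one limit, and there are no jumps. In the example above, $a$ becomes a coordinate on $M=\mathbb A^1$.

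In the cases of most interest $\nu$ reduces to something familiar.

\begin{theorem*}[\ref{gor}] Suppose $\Gamma$ is not log canonical and all its curves are rational, as happens when the link is a rational homology sphere. Then the Gorenstein singularities with a volume form, with graph $\Gamma$ and given geometric genus, have a quasi-affine coarse moduli space.
\end{theorem*}

The graph and the geometric genus are precisely what is held constant in an equisingular family, so no further stratification is needed here. For rational singularities one can say much more.

\begin{theorem*}[\ref{rat}, \ref{leaf}] Let $\Gamma$ be a rational graph, not log canonical, in which no node has integral discrepancy.
\begin{enumerate}
\item All pairs $(V,\omega)$ with graph $\Gamma$ form a single irreducible affine variety $M$, with finite quotient singularities, of dimension $h^1(-(K_X+E))$.
\item The pairs with a given underlying singularity form an irreducible subset of $M$, of codimension $h^1(S_X)$.
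\end{enumerate}
\end{theorem*}

Thus the two sides of the Rational Conjecture are a dimension and a codimension in the same variety. If one uses Poisson structures instead, there is a similar statement for \emph{every} rational graph. When $V$ is smooth, it extends Arnold's classification \cite{arn} of planar Poisson structures from the $ADE$ curves to all reduced degeneracy curves.

\begin{remark*} Laufer \cite{taut} determined the graphs for which the answer to the Problem is a point. Laudal--Pfister \cite{lp} and Greuel--Hertling--Pfister \cite{ghp} studied semi-quasihomogeneous hypersurfaces with a fixed principal part; the moduli spaces of \cite{ghp} require fixing a Hilbert function of the Tjurina algebra. Hertling \cite{her} constructed analytic moduli spaces for functions with an isolated critical point, up to right equivalence. These constructions start from a defining equation. We know of no earlier one for general normal surface singularities, or even for the rational ones.
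\end{remark*}

The main point is separatedness. Following Grauert \cite{gr} and Laufer, one builds $X$ from $E$ one infinitesimal neighborhood at a time, and must divide by a unipotent group. Fixing the dimension of the stabilizers does not in general make such a quotient separated: translations act freely on the polynomials $ax^2+bx+c$ with $b^2-4ac=1$, and the quotient is a line with two origins. What saves us is a numerical feature of surfaces. Measure orders of vanishing in multiples of the log canonical cycle $Z$. Then \emph{volume-preserving vector fields have order at least $1$, while moduli occur only in orders at most $2$}. Hence there is no room for a nonlinear term, and the group acts by translations in the fibers of an affine bundle.

Here is the plan. Section $2$ replaces $X$ by an orbifold, and Section $3$ sets up its finite-order neighborhoods. Section $4$ proves the two bounds just mentioned, and studies the critical order $1$. The tool is a logarithmic de Rham complex, used in \cite{w85} for Gorenstein singularities and in twisted form in \cite{bpss}. Section $5$ treats the data on the reduced exceptional curve, and Section $6$ constructs the moduli space. Section $7$ specializes to Gorenstein and rational singularities, and Section $8$ describes what happens when the form is forgotten.

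\section{The orbifold resolution}

By a singularity $V$ we mean the spectrum of a complete normal two-dimensional local $\C$-algebra with residue field $\C$; it may be regular. Let $C\subset V$ be a reduced curve with $c\geq 0$ branches. Let $(X,E)$ be the minimal resolution on which $E+C$ has simple normal crossings, where $C$ also denotes the proper transform. The graph $\Gamma$ has an arrow for each branch of $C$, and $t_i=E_i\cdot(E+C-E_i)$. Put $g=\sum g_i$.

\begin{definition} Suppose $K_V+C$ has finite order $m$ in the class group. A \emph{volume form} on $(V,C)$ is a generator $\omega$ of $\OO_V(m(K_V+C))$. We call $(V,C,\omega)$ a \emph{triple of index $m$}. Set $\epsilon=1$ if $m=1$ and $C\neq\emptyset$, and $\epsilon=0$ otherwise.
\end{definition}

Log canonical pairs have a well-known classification, and are recognized by their graphs. \emph{From now on they are excluded.}

A \emph{twig} is a maximal chain of rational exceptional curves, the first of valence $1$ and the others of valence $2$. Each twig is attached to a star. Contract the twigs to cyclic quotient singularities, and view the result as a smooth orbifold. Let $D=\sum D_i$ be the image of $E$, and $Y$ the completion of the orbifold along $D$. Near an orbifold point, $(Y,D)$ is the quotient of $(\C^2,\{y=0\})$ by a group $\mu_n$ acting faithfully on each coordinate. Each $D_i$ is either a star, or a rational curve of valence $2$ without orbifold points. Write
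$$S=\Theta_Y(-\log (D+C)),\qquad \Lambda=\wedge^2S=\OO_Y(-P),\qquad P=K_Y+D+C.$$
The \emph{log canonical cycle} is the rational cycle $Z=\sum z_iD_i$ numerically equivalent to $-P$.

\begin{lemma}\label{orb}
\begin{enumerate}
\item $P\cdot D_i\geq 0$ for all $i$, with at least one strict inequality. All $z_i$ are positive.
\item A volume form is a nowhere zero section of $\Lambda^{-m}(mZ)$.
\item The sheaves $\OO$, $S$, $\Lambda$ have the same cohomology on $Y$ as their analogues on $X$.
\end{enumerate}
\begin{proof} One has $P\cdot D_i=2g_i-2+t_i-\sum 1/n$, summed over the orbifold points of $D_i$. This is negative only if $D=D_i$ is rational with three twigs and no arrow. If $P\cdot D_i\leq 0$ for all $i$, the pair is log canonical. This gives the inequalities, and positivity of $Z$ follows from negative definiteness. For $(2)$, the divisor of $\omega$ as a section of $\OO(mP)$ is supported on $D$, so it equals $-mZ$.

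Near a twig $X$ is toric, with boundary $E+R$, where $R$ is a curve transverse to the end of the twig. Then $\Lambda_X\cong\OO(R)$, and $S_X$ is an extension of the normal bundle of $R$ by $\OO^2$. So the higher direct images under the contraction vanish. Each ray of the twig is a combination of the two outer rays with coefficients in $(0,1)$. Hence a monomial of order $\geq -1$ along $R$ and $\geq 0$ along $D$ is regular along the twig. Thus the direct images are reflexive, and $(3)$ follows.
\end{proof}
\end{lemma}

Conversely, any formal orbifold of this type comes from a singularity, by resolving and contracting \cite{art}. Since $Y$ is canonically attached to $(V,C)$, classifying triples is the same as classifying the $(Y,D,C,\omega)$.

\begin{definition} A \emph{family} over a scheme $T$ of finite type is a formal orbifold $Y$, smooth over $T$, with a relative simple normal crossings divisor $D+C$ and a nowhere zero section $\omega$ of $\Lambda^{-m}(mZ)$. We require that $D$ be proper over $T$, that $Y$ be complete along $D$, and that the fibers come from triples of index $m$ with graph $\Gamma$.
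\end{definition}

By the proof of the Lemma, the neighborhood of a twig is rigid. So twigs may be contracted or restored in families, and a family is simply a formal simultaneous resolution together with a relative volume form. In particular, an equisingular deformation in the sense of \cite{wes}, equipped with a form, gives a family.

Locally choose an $m$-th root $\eta$ of $\omega$. It is a multi-valued logarithmic $2$-form, of order $-z_i$ along $D_i$. Contraction with $\eta$ turns the exterior derivative into a complex
\begin{equation}\label{dr}
\Lambda\xrightarrow{\ \partial\ } S\xrightarrow{\ \dv\ }\OO,\qquad \iota_{\partial h}\eta=d(\iota_h\eta),\qquad (\dv v)\,\eta=d(\iota_v\eta),
\end{equation}
independent of the choice of root. The fields $\partial h$ are called \emph{Hamiltonian}. With $\Theta=H^0(S)$, define
$$q=\dim\ \{v\in\Theta:\ \dv v=0\}/\partial H^0(\Lambda),\qquad \nu=h^1(\Lambda)+q.$$
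Any other volume form is $u^m\omega$ for a unit $u$, and its complex is the conjugate of \eqref{dr} by $u$. So $q$ and $\nu$ depend only on $(V,C)$. The deformations of the triple will be governed by the complex
$$\G=[\,S\xrightarrow{\ \dv\ }\OO\,],\quad\text{in degrees $0$ and $1$}.$$

\section{Jets and their extensions}

Fix $\Gamma$ and $m$. Until the end of the proof of Theorem \ref{main}, all objects are \emph{marked}: their dual graph is identified with $\Gamma$.

For a cycle $A=\sum a_iD_i\geq D$, we wish to remember the curve $A\subset Y$ along with the restrictions of the line bundles $\OO(D_i)$, $\OO(C_j)$ and their canonical sections. If $D+C$ has $N$ components, these bundles and sections define a morphism from $Y$ to the stack $\mathcal A=[\mathbb A^N/\mathbb G_m^N]$. It is smooth and representable, with relative tangent bundle $S$. The curve $A$ is the inverse image of the substack $\mathcal A_A$ given by $\prod x_i^{a_i}=0$.

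\begin{definition} An \emph{$A$-jet} over $T$ consists of
\begin{enumerate}
\item a Deligne--Mumford stack, proper over $T$, with a smooth representable morphism to $\mathcal A_A\times T$ of relative dimension $2$; we write $S$ for the relative tangent bundle and $\Lambda=\wedge^2S$;
\item a nowhere zero section $\omega$ of $\Lambda^{-m}(mZ)$.
\end{enumerate}
On each fiber the zero loci of the $x_i$ must have the incidences, genera, orbifold points and self-intersections prescribed by $\Gamma$. Further, there must be no $k$ with $0<k<m$ for which $kZ$ is integral and $\Lambda^{-k}(kZ)$ is trivial on the reduced fiber. Let $\J_A$ be the stack of $A$-jets.
\end{definition}

The last condition concerns the order of a torsion line bundle, so it is open and closed. Since roots of $\omega$ lift uniquely to infinitesimal neighborhoods, it says that the index is exactly $m$. Thus a family is the same as a compatible system of $A$-jets, for all $A$.

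For cycles $0\leq A\leq A'$, put $\G(A,A')=\G(-A)/\G(-A')$. In local coordinates,
$$\dv(x^ay^bv)=x^ay^b\bigl(\dv v+a\,v(x)/x+b\,v(y)/y\bigr),$$
and similarly for $\partial$. Therefore \emph{$\G(A,A')$ is determined by the jet on any cycle containing $A'-A$}.

\begin{lemma}\label{ext} Consider an $A$-jet over an affine scheme $T$, and let $A\leq A'\leq 2A$. The obstruction to extending it to an $A'$-jet lies in $\HH^2(\G(A,A'))$. If it vanishes, the isomorphism classes of extensions form a torsor under $\HH^1(\G(A,A'))$, and each extension has automorphism group $\HH^0(\G(A,A'))$. All this is compatible with base change.
\begin{proof} The ideal of $\mathcal A_A$ in $\mathcal A_{A'}$ has square zero, and pulls back to $I=\OO(-A)/\OO(-A')$. A smooth morphism extends locally, uniquely up to isomorphism, and the sheaf of automorphisms of an extension is $S\otimes I$ (see \cite{ols}). The local extensions of $\omega$ form a torsor under $I$, where $f$ acts as multiplication by $(1+f)^m$. An automorphism $v\in S\otimes I$ acts on them by $f=\dv v$.

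Choose local extensions $(Y_\alpha,\omega_\alpha)$ on an affine cover, and isomorphisms $\phi_{\alpha\beta}$ on the overlaps. The failure of the $\phi_{\alpha\beta}$ to glue, and to match the forms, is a \v Cech $2$-cocycle of $\G(A,A')$. The choices form a torsor under the $1$-cochains, and isomorphisms between solutions are given by $0$-cochains.
\end{proof}
\end{lemma}

The terms of $\G(A,A')$ are coherent and flat over $T$, and the differential is $\OO_T$-linear. So the usual theory of cohomology and base change applies. The top non-zero $\HH^i$ commutes with base change. If $T$ is reduced and all $h^i$ are locally constant, then all $\HH^i$ are locally free and commute with base change.

\section{Vanishing theorems}

For a real number $s\geq 0$, and $\mathcal F$ any of $\OO,S,\Lambda,\G$, define
$$F_s\mathcal F=\mathcal F(-\lceil sZ\rceil),\qquad F_{>s}\mathcal F=\mathcal F(-\lfloor sZ\rfloor-D),\qquad \gr_s\mathcal F=F_s\mathcal F/F_{>s}\mathcal F.$$
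The graded piece lives on the reduced curve $D^s$, the sum of those $D_i$ for which $sz_i$ is an integer. It is non-zero only for a discrete set of $s$, and depends only on the $D$-jet. In this section we work over $\C$.

\begin{lemma}\label{res} If $s\neq 1$, then $0\rightarrow\gr_s\Lambda\rightarrow\gr_sS\rightarrow\gr_s\OO\rightarrow 0$ is exact. Hence $\HH^i(\gr_s\G)=H^i(\gr_s\Lambda)$, and $\HH^2(\gr_s\G)=0$.
\begin{proof} This is the standard residue argument (\cite{ev}, \S 2). Adding the components of $D^s$ one at a time, it suffices to treat the restriction to $D_i$ of the twist of \eqref{dr} by $\OO(-A)$, where $a_i=sz_i$. If $y$ is a local equation of $D_i$, then $y\partial/\partial y$ is a well-defined global section of $S\otimes\OO_{D_i}$. On the corresponding forms its Lie derivative is multiplication by their order, $a_i-z_i=(s-1)z_i\neq 0$. By Cartan's formula, contraction with $y\partial/\partial y$ gives a contracting homotopy.
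\end{proof}
\end{lemma}

\begin{lemma}\label{neg} Let $L$ be a line bundle on $D^s$, numerically equivalent to $-aP-B$. Here $a\geq 0$, and $B$ is an effective $\Q$-divisor whose support contains $D-D^s$ and lies in $C+D-D^s$. If $H^0(L)\neq 0$, then $a=0$, $B=0$, $D^s=D$, and $L$ is trivial.
\begin{proof} All degrees of $L$ are $\leq 0$, so on each component a section is either zero or nowhere zero. A non-zero section therefore trivializes $L$ on a connected component of $D^s$. This component cannot meet $B$. As $D$ is connected, it is all of $D$, and $B=0$. Finally $a=0$ by Lemma \ref{orb}(1).
\end{proof}
\end{lemma}

Two divisors as in the Lemma are
$$B_s=\lceil sZ\rceil-sZ,\qquad B_s'=C+D-D^s-B_s.$$
The dualizing sheaf of $D^s$ is the restriction of $P-C-(D-D^s)$. So on $D^s$ one has the numerical equivalences
\begin{equation}\label{deg}
\begin{gathered}
\gr_s\Lambda\equiv (s-1)P-B_s,\\
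K_{D^s}-\gr_s\Lambda\equiv(2-s)P-B'_s,\qquad K_{D^1}-\gr_1\OO\equiv -B_1'.
\end{gathered}
\end{equation}
The two Lemmas and Serre duality now give

\begin{proposition}[Vanishing Theorem]\label{van}
$\HH^0(\gr_s\G)=0$ for $s<1$, and $\HH^1(\gr_s\G)=0$ for $s>2$. The same holds for $\gr_s\Lambda$.
\end{proposition}

The order $s=1$ requires a separate argument.

\begin{proposition}\label{one}
\begin{enumerate}
\item $h^2(\gr_1\G)$ is $1$ if $m=1$ and $C=\emptyset$, and $0$ otherwise. In either case, every $\lceil Z\rceil$-jet over $\C$ extends to $\lfloor Z\rfloor+D$.
\item $h^0(\gr_1\G)$ is locally constant on $\J_D$. If $m=1$, it equals $g+c$.
\item $h^1(\gr_1\G)=h^0(\gr_1\G)+h^1(\gr_1\Lambda)-\epsilon$, and this is locally constant on $\J_D$.
\end{enumerate}
\begin{proof} $(1)$ The space $\HH^2$ is the cokernel of $H^1(\gr_1S)\rightarrow H^1(\gr_1\OO)$. By \eqref{deg} and Lemma \ref{neg}, the target vanishes unless $m=1$ and $C=\emptyset$. In that case $Z$ is integral and $\gr_1\OO\cong K_D$.

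Take a $Z$-jet; by Lemmas \ref{ext} and \ref{res}, every $D$-jet comes from one. Extend it in any way to a formal orbifold, disregarding the form; there is no obstruction, since coherent $H^2$ vanishes on a curve. Then $\Lambda^{-1}(Z)$ restricts to the dualizing sheaf of $Z+D$, and $\omega$ is a section of the last term of
$$0\rightarrow K_D\rightarrow K_{Z+D}\rightarrow K_{Z+D}\otimes\OO_Z\rightarrow 0.$$
The map $H^1(K_D)\rightarrow H^1(K_{Z+D})$ is dual to the surjection $H^0(\OO_{Z+D})\rightarrow H^0(\OO_D)=\C$, so is injective. Thus $\omega$ extends to $Z+D$. As this holds for \emph{every} choice of extension, the map $H^1(\gr_1S)\rightarrow H^1(K_D)=\C$ is zero.

$(2)$ Put $L=\gr_1\Lambda$, so $\omega$ gives $L^m\cong\OO(-mB_1)$ on $D^1$. We have $\gr_1S=\Omega^1_Y(\log(D+C))\otimes L$. For $D_i\subset D^1$, let $\Sigma_i$ be its intersection with the rest of $D+C$. There is a residue sequence
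$$0\rightarrow K_{D_i}(\Sigma_i)\otimes L\rightarrow \gr_1S\otimes\OO_{D_i}\rightarrow L\otimes\OO_{D_i}\rightarrow 0.$$
A section of the middle term has a residue $\rho_i$ along $D_i$, and at each $p\in\Sigma_i$ a residue $\sigma_{i,p}$ along the other branch. There are two cases, and which one occurs is locally constant on $\J_D$.

If $L$ is trivial on $D_i$, trivialize it by an $m$-th root of $\omega^{-1}$. Then $\rho_i$ is a constant. The extension class of the sequence is the Chern class of the normal bundle, so the residues are subject to the single relation
$$\rho_i\,D_i^2+\sum_p\sigma_{i,p}=0.$$
The sections with all residues zero form a space of dimension $g_i$.

If $L$ is not trivial on $D_i$, then $\rho_i=0$, as $\deg L\leq 0$. Let $\Sigma_i'$ consist of the points of $\Sigma_i$ which are not nodes of $D^1$. The bundle $L^{-1}(-\Sigma'_i)$ has negative degree on $D_i$ if $\Sigma_i'\neq\emptyset$, and otherwise is non-trivial of degree zero. So $H^1(K_{D_i}(\Sigma_i')\otimes L)=0$. Hence the $\sigma_{i,p}$ at the nodes of $D^1$ are arbitrary, and Riemann--Roch gives the dimension of the space where they vanish.

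Sections glue at a node $p\in D_i\cap D_j$ exactly when $\sigma_{i,p}=\rho_j$ and $\sigma_{j,p}=\rho_i$ in $L_p$. Our trivializations differ there by $m$-th roots of unity. Thus $h^0(\gr_1S)$ is determined by a linear system with locally constant coefficients. Moreover, on $D_i$ the divergence of a section is, up to sign, the derivative of $\rho_i$, which is zero. So $\HH^0(\gr_1\G)=H^0(\gr_1S)$. If $m=1$, then $L=\OO_D$; by negative definiteness, the $c$ residues along $C$ are arbitrary and determine the $\rho_i$.

$(3)$ Twists of the residue sequences show that $\chi(\gr_1\G)=\chi(L)$. By Lemma \ref{neg}, $h^0(L)$ is $1$ if $m=1$ and $0$ otherwise. Now use $(1)$ and $(2)$.
\end{proof}
\end{proposition}

So up to order $1$ no dimension can jump. All the jumping is concentrated in one connecting homomorphism,
\begin{equation}\label{delta}
\delta:\HH^0(\gr_1\G)\rightarrow\HH^1(F_{>1}\G/F_{>2}\G).
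\end{equation}

\begin{proposition}\label{nu} For any triple, $q=\dim\ker\delta$, and
$$\sum_{0\leq s\leq 1}h^1(\gr_s\G)+\dim\coker\delta=\nu-\epsilon.$$
\begin{proof} Passing to the limit in Lemma \ref{res} and Proposition \ref{van}, one has $\HH^i(F_{>1}\G)=H^i(F_{>1}\Lambda)$, while $F_{>2}\G$ has no higher cohomology. So the target of $\delta$ is $H^1(F_{>1}\Lambda)$. Also $\HH^0(\G)=\HH^0(F_1\G)$ and $H^0(\Lambda)=H^0(F_1\Lambda)$.

The space $H^0(\gr_1\Lambda)$ is zero unless $m=1$, when it is spanned by the global section $\omega^{-1}$, which is killed by $\partial$. Hence $\partial H^0(\Lambda)=\HH^0(F_{>1}\G)$, which gives $q=\dim\ker\delta$. It also follows that
$$h^1(\Lambda)=\sum_{0\leq s\leq 1}h^1(\gr_s\Lambda)+h^1(F_{>1}\Lambda).$$
Since $\dim\coker\delta=h^1(F_{>1}\Lambda)-h^0(\gr_1\G)+q$, the formula follows from Lemma \ref{res} and Proposition \ref{one}(3).
\end{proof}
\end{proposition}

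\section{Restriction to $D$}

A $D$-jet consists of roots of line bundles on the components, plumbed together at the nodes. Such data appear in the work of Dolgachev \cite{dol} for star-shaped graphs, and of Popescu-Pampu \cite{pp} in general. Let $M_0=\prod M_{g_i,t_i}$ be the product, over the stars, of the coarse moduli spaces of smooth pointed curves.

\begin{proposition}\label{base}
\begin{enumerate}
\item $\J_D$ is a smooth Deligne--Mumford stack of finite type, of dimension $h^1(\gr_0\G)$.
\item A stack of finite type which is affine (resp.\ quasi-affine) over $\J_D$ has a coarse moduli space, of finite type and affine (resp.\ quasi-affine) over $M_0$.
\item If $\Gamma$ is a tree of rational curves, then $\J_D$ is connected.
\end{enumerate}
\begin{proof} We may ignore the open and closed condition on the index. Restricted to $D_i$, a jet consists of a pointed orbifold curve, a normal bundle $N_i$ with prescribed degree and local characters, and a trivialization $\omega_i$ of
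$$K_{D_i}(\Sigma_i)^{m}\otimes N_i^{mz_i}\otimes\OO_{D_i}\Bigl(\sum_{j\neq i}mz_j\,D_j\cap D_i\Bigr).$$
Let $\mathcal R_i$ be the stack of such data. The orbifold curve is determined by the underlying $t_i$-pointed curve. On the latter, $(N_i,\omega_i)$ amounts to an $mz_i$-th root of a given line bundle; recall that $z_i>0$. So for a star, $\mathcal R_i$ is a $\mu_{mz_i}$-gerbe over a finite \'etale cover of the stack $\mathcal M_{g_i,t_i}$. For any other component, the automorphisms of $(\mathbb P^1,0,\infty,N_i)$ form a two-dimensional torus, acting transitively on the choices of $\omega_i$. Then $\mathcal R_i$ is the classifying stack of a diagonalizable group.

To glue at a node $p\in D_i\cap D_j$, one chooses isomorphisms
$$\lambda:N_i|_p\rightarrow T_pD_j,\qquad \lambda':N_j|_p\rightarrow T_pD_i,$$
subject to the one condition
\begin{equation}\label{plumb}
\lambda^{mz_i}\omega_i(p)=(-1)^m(\lambda')^{mz_j}\omega_j(p).
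\end{equation}
The solutions form a torsor under the kernel of a non-trivial character of $\mathbb G_m^2$. Thus $\J_D\rightarrow\mathcal R=\prod\mathcal R_i$ is smooth, affine and surjective. As in Lemma \ref{ext}, the infinitesimal automorphisms and deformations of a $D$-jet are $\HH^0$ and $\HH^1$ of $\gr_0\G$. The first vanishes by Proposition \ref{van}, proving $(1)$.

The stack $\mathcal R$ is the product of a separated Deligne--Mumford stack and the classifying stack of a diagonalizable group. So it has a good moduli space in the sense of \cite{alp}, finite over $M_0$. By (\cite{alp}, 4.14 and 4.16), any stack $\mathcal Y$ which is affine and of finite type over $\mathcal R$ has a good moduli space, affine and of finite type over $M_0$. The map to this space is surjective, closed, universal for maps to schemes, and separates closed points. If $\mathcal Y$ is affine over $\J_D$, its stabilizers are finite, so all its $\C$-points are closed. The map is then bijective on $\C$-points, so is a coarse moduli space, and every open substack is the inverse image of an open set. This proves $(2)$.

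In $(3)$, $\mathcal R$ is connected, since roots are unique in genus $0$. The automorphism group $\mu_{mz_i}$ of $(N_i,\omega_i)$ permutes transitively the components of the solution set of \eqref{plumb}. Choose a root of the tree and move outward, using the group of each vertex to adjust the edge by which it is reached. This shows that the fibers of $\J_D\rightarrow\mathcal R$ are connected modulo automorphisms.
\end{proof}
\end{proposition}

\section{Construction of the moduli space}

We pass through the three cycles
$$A_0=\lceil Z\rceil,\qquad A_1=\lfloor Z\rfloor+D,\qquad A_2=\lfloor 2Z\rfloor+D.$$
One has $D\leq A_0\leq A_1\leq A_2$. Since $\lfloor 2z\rfloor\leq\lfloor z\rfloor+\lceil z\rceil$, one also has the crucial inequality
$$(*)\qquad A_2\leq A_0+A_1.$$
By an \emph{affine bundle} we mean a torsor under a vector bundle.

\begin{proposition}\label{low} The morphism $\J_{A_0}\rightarrow\J_D$ is a composite of affine bundles. There is a further affine bundle $\N\rightarrow\J_{A_0}$, whose sections over an affine scheme are the isomorphism classes of extensions to $A_1$. Thus $\N$ is affine over $\J_D$, and smooth of dimension $\sum_{0\leq s\leq 1}h^1(\gr_s\G)$.
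\begin{proof} Apply Lemma \ref{ext} to the successive steps from $\lceil sZ\rceil$ to $\lfloor sZ\rfloor+D$, for $0<s\leq 1$. If $s<1$, then $\gr_s\G$ has only an $\HH^1$, which is therefore a vector bundle on $\J_D$. Extensions exist, have no automorphisms, and form a torsor under this bundle.

If $s=1$, all the $\HH^i$ are vector bundles compatible with base change, by Proposition \ref{one} and the smoothness of $\J_D$. The obstruction is a section of a vector bundle on the smooth stack $\J_{A_0}$. It vanishes at each point by Proposition \ref{one}(1), hence is zero.
\end{proof}
\end{proposition}

\begin{proposition}\label{high} Over an affine scheme, every $A_2$-jet extends to a family, unique up to isomorphism.
\begin{proof} For $s>2$, both $\HH^1$ and $\HH^2$ of $\gr_s\G$ vanish. By Lemma \ref{ext}, jets and isomorphisms of jets extend at every step.
\end{proof}
\end{proposition}

\begin{remark} If $E$ is one smooth curve of self-intersection $-d$ and $C=\emptyset$, then $z=(2g-2)/d$. So $A_2=D$ exactly when $d>4g-4$, which is Grauert's bound for a singularity to be a cone \cite{gr}.
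\end{remark}

It remains to go from $A_1$ to $A_2$. We do this in a single step, since the intermediate orders need not have cohomology of constant dimension.

\begin{lemma}\label{key} There is a coherent sheaf $Q$ on $\N$, with fibers $\coker\delta$, having the following property. Let $T\rightarrow\N$ be a morphism, with $T$ affine. Then the families inducing it, up to isomorphisms which are the identity on the $A_0$-jet, form a non-empty torsor under $H^0(T,Q_T)$, functorially in $T$.
\begin{proof} Choose an $A_1$-jet representing $T\rightarrow\N$. By $(*)$, this jet determines the exact sequence
$$0\rightarrow\G(A_1,A_2)\rightarrow\G(A_0,A_2)\rightarrow\G(A_0,A_1)\rightarrow 0,$$
and its two outer terms are determined by the $A_0$-jet alone. So the connecting homomorphism $\delta$ of \eqref{delta} is defined over $T$, is $\OO_T$-linear, and depends only on $T\rightarrow\N$. Its source commutes with base change by Proposition \ref{one}. So does its target, because $\HH^2(\G(A_1,A_2))=0$ on all fibers (Lemma \ref{res}). The cokernels therefore define a coherent sheaf $Q$.

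By Proposition \ref{high} we may classify $A_2$-jets in place of families. As $A_2\leq 2A_1$, Lemma \ref{ext} shows that the extensions of our $A_1$-jet form a non-empty torsor under the target of $\delta$. We must divide by the automorphisms of the $A_1$-jet which are trivial on $A_0$; these form the source of $\delta$. We claim that such an automorphism $\theta$ acts as translation by $\delta(\theta)$, up to a universal sign.

Fix any extension. On an affine cover, lift $\theta$ to sections $\theta_\alpha$ of $S(-A_0)/S(-A_2)$. These are nilpotent, and the $\phi_\alpha=\exp\theta_\alpha$ are local automorphisms of the extension, disregarding the form, which lift $\theta$. The difference between the extension and its transform by $\theta$ is the class of the cocycle
$$\bigl(\phi_\alpha\phi_\beta^{-1},\ \phi_\alpha^*\omega/\omega\bigr).$$
Now $\theta_\alpha-\theta_\beta$ and $\dv\theta_\alpha$ vanish on $A_1$, while $\theta_\alpha$ vanishes on $A_0$. By $(*)$, the expressions
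$$[\theta_\alpha,\theta_\beta]=[\theta_\alpha,\theta_\beta-\theta_\alpha],\qquad \theta_\alpha(\dv\theta_\alpha),\qquad (\dv\theta_\alpha)^2$$
all vanish on $A_2$. Therefore
$$\phi_\alpha\phi_\beta^{-1}=1+(\theta_\alpha-\theta_\beta),\qquad \phi_\alpha^*\omega=(1+\dv\theta_\alpha)^m\,\omega.$$
So the cocycle is $(\theta_\alpha-\theta_\beta,\dv\theta_\alpha)$, which represents $\delta(\theta)$ whatever the extension. The claim and the Lemma follow.
\end{proof}
\end{lemma}

Thus a triple is classified by a point of the smooth stack $\N$, together with a vector modulo the image of one matrix depending on that point.

\begin{theorem}\label{main} Fix a graph $\Gamma$ which is not log canonical, and integers $m$ and $\nu$. The functor of families with these invariants, over reduced schemes, has a coarse moduli space $M$. It is of finite type and quasi-affine over $M_0/\Aut\Gamma$, hence quasi-projective. Its dimension is at most $\nu-\epsilon$.
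\begin{proof} By Propositions \ref{nu} and \ref{low}, a triple lying over $y\in\N$ has
\begin{equation}\label{dim}
\nu-\epsilon=\dim_y\N+\dim Q\otimes\C(y).
\end{equation}
So $\nu$ is an upper semi-continuous function on $\N$. Let $\N^\nu$ be the reduced locally closed substack where it takes the given value. There $Q$ has locally constant rank, hence is locally free. By Lemma \ref{key}, the isomorphism classes of families over $\N^\nu$ are represented by an affine bundle $\mathcal M\rightarrow\N^\nu$. This $\mathcal M$ is reduced, of dimension at most $\nu-\epsilon$, and quasi-affine over $\J_D$. By Proposition \ref{base}, it has a coarse moduli space $M'$, quasi-affine over $M_0$.

The points of $M'$ are the isomorphism classes of marked triples. A marked family over a reduced $T$, with the given $\nu$, defines $T\rightarrow\mathcal M\rightarrow M'$. Conversely, a morphism from an affine scheme to $\mathcal M$ comes from a family, unique up to isomorphism. So a natural transformation from the functor of marked families to a scheme defines a morphism on $\mathcal M$, which factors uniquely through $M'$. Thus $M'$ is the coarse moduli space of marked triples. Any family can be marked after passing to an $\Aut\Gamma$-torsor, so $M=M'/\Aut\Gamma$ is as required.
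\end{proof}
\end{theorem}

\begin{corollary}\label{sep} Consider two families over a reduced scheme $T$, with the same constant $\Gamma$, $m$ and $\nu$. The points of $T$ at which the fibers are isomorphic form a closed set. In particular, if the fibers of such a family over a dense set are isomorphic to one another, then all its fibers are.
\end{corollary}

\section{Gorenstein and rational singularities}

Suppose $m=1$. Then $F_1\Lambda\cong\OO_Y$, so Proposition \ref{van} gives
\begin{equation}\label{pg}
h^1(\Lambda)=p_g-\sum_{0\leq s<1}\chi(\gr_s\Lambda),
\end{equation}
where $p_g=h^1(\OO)$ is the geometric genus and the sum depends only on $\Gamma$. By Propositions \ref{one}(2) and \ref{nu}, one has $0\leq q\leq g+c$.

\begin{theorem}\label{gor} Suppose $\Gamma$ is not log canonical, has no arrows, and has all $g_i=0$. Then the Gorenstein singularities with a volume form, with graph $\Gamma$ and given $p_g$, have a quasi-affine coarse moduli space.
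\begin{proof} Here $q=0$, so by \eqref{pg} fixing $\nu$ is the same as fixing $p_g$. The varieties $M_{0,t}$ are affine. Apply Theorem \ref{main}.
\end{proof}
\end{theorem}

\begin{example}\label{e12} For the surfaces $V_a$ of the Introduction, $D$ is a line with orbifold points of orders $2,3,7$, and $Z=D$. Here $\N$ is a point and $Q=H^1(K_D)=\C$, so $M=\mathbb A^1$. Let $\omega_a=dy\wedge dz/x$. Weighted scaling gives
$$(V_{\lambda^2},\omega_{\lambda^2})\cong(V_1,\lambda\omega_1).$$
Multiplying the form by $\lambda$ acts on $Q$ with weight $2$, as it does on $a$. So the classifying map from the $a$-line to $M$ is equivariant and non-constant, hence an isomorphism. The parameter which was lost in the jump has become the scale of the form.
\end{example}

Now let $V$ be rational. A line bundle on $X$ is determined by its degrees, so $K_V+C$ has finite order, and $m$ depends only on $\Gamma$. The stars are the nodes, and the discrepancy of $D_i$ is $-1-z_i$.

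\begin{theorem}\label{rat} Let $\Gamma$ be the graph of a pair $(V,C)$, not log canonical, with $V$ rational or smooth. Suppose that either
\begin{enumerate}
\item $C=\emptyset$, and no node has integral discrepancy; or
\item $C\neq\emptyset$ and $m=1$.
\end{enumerate}
Then $\nu$ is determined by $\Gamma$. The moduli space $M$ of all triples with graph $\Gamma$ is an irreducible affine variety with finite quotient singularities. Its dimension is $h^1(-(K_X+E))$ in case $(1)$, and $h^1(-(K_X+E+C))+c-1$ in case $(2)$.
\begin{proof} In case $(1)$, $h^1(\Lambda)$ depends only on $\Gamma$ (\cite{wmu}, (4.4)). We claim $q=0$. Along a chain joining two nodes one has $z_{i-1}+z_{i+1}=-D_i^2\,z_i$. If two consecutive coefficients were integers, so would be those of the nodes. Hence $D^1$ is a disjoint union of rational curves of valence $2$. On each of them the integer $B_1\cdot D_i$ lies strictly between $0$ and $2$. So both outer terms of the residue sequence have degree $-1$, and $H^0(\gr_1S)=0$. The claim follows from Proposition \ref{nu}.

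In case $(2)$, $h^1(\Lambda)$ is given by \eqref{pg}, with $p_g=0$. A multiple of each branch of $C$ is the divisor of a function $f_j$. The closed logarithmic forms $df_j/f_j$ have independent residues along $C$, so $q\geq c$. As $g=0$, we get $q=c$.

So in both cases $\N^\nu=\N$. The stack $\mathcal M$ is then a tower of affine bundles over $\J_D$. By Proposition \ref{base}, it is smooth and connected, with coarse space affine over the affine variety $M_0$. The singularities of $M$ are finite quotients by Luna's slice theorem, and its dimension is $\nu-\epsilon$ by \eqref{dim}.
\end{proof}
\end{theorem}

\begin{remark} Case $(2)$ applies to every rational graph. Choose an integral cycle $Z'$ for which all the numbers $-(K_X+E+Z')\cdot E_i$ are large, and attach that many arrows to $E_i$. Every singularity with the original graph then occurs in $M$.
\end{remark}

\begin{example} Let $\Gamma$ be star-shaped, with a central $(-t)$-curve and $t\geq 4$ arms, each a chain of $n-1\geq 2$ curves of self-intersection $-2$. This graph is rational, and $z=n-1-2n/t$. The bundle $\gr_{k/z}\Lambda$ has the cohomology of a line bundle on $\mathbb P^1$ of degree $2-t+t\lfloor (k+1)/n\rfloor$. So if $t$ does not divide $2n$, then
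$$\dim M=(t-3)(n-1).$$
Only $t-3$ of these moduli are cross-ratios. For $t=4$ the last modulus occurs in order exactly $2$, so Proposition \ref{high} is sharp.
\end{example}

\begin{example} If $V$ is smooth, a triple is a Poisson structure $f\,\partial/\partial x\wedge\partial/\partial y$ with $f$ reduced. For the $ADE$ curves $h^1(\Lambda)=0$, and one finds the $c-1$ moduli of Arnold \cite{arn}. For an ordinary $n$-fold point with $n\geq 3$, one has $z=n-2$ and $\gr_{k/z}\Lambda=\OO_{\mathbb P^1}(2-n+k)$. So $M$ is affine, of dimension $\binom{n-2}{2}+n-1$.
\end{example}

\section{Forgetting the form}

To recover the classification of the singularities themselves, one must know which points of $M$ belong to a given pair $(V,C)$. The answer is given by Moser's path method, as in Varchenko's work on hypersurfaces \cite{var}.

Fix one volume form $\omega$, and put $W=\OO_V/\dv\Theta$. Since $\HH^1(F_{>2}\G)=0$, the subspace $\dv\Theta$ contains $H^0(F_{>2}\OO)$, hence a power $\mathfrak m^k$ of the maximal ideal. So $W$ has finite dimension. Let $W^\circ\subset W$ be the image of the units; it is all of $W$ or the complement of a hyperplane.

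\begin{proposition}\label{moser} The map $u\mapsto u^m\omega$ identifies the isomorphism classes of volume forms on $(V,C)$ with the quotient of $W^\circ$ by a finite linear group. They form an irreducible constructible subset of $M$, of dimension $\dim W$.
\begin{proof} Suppose $u_0,u_1$ are units with $u_1-u_0=\dv v$. Let $\tau$ run along a path from $0$ to $1$ in $\C$, chosen so that $u_\tau=u_0+\tau\dv v$ remains a unit. The Lie derivative of $u_\tau\eta$ along $-v/u_\tau$ is $-(\dv v)\eta$. Integrating this time-dependent field modulo each power of $\mathfrak m$ gives an automorphism carrying $u_1^m\omega$ to $u_0^m\omega$.

Conversely, consider the group of pairs $(\phi,w)$, with $\phi\in\Aut(V,C)$ and $\phi^*\omega=w^m\omega$. It acts on $\OO_V$ by $u\mapsto w\,\phi^*u$, and its orbits on the units are the isomorphism classes of forms. It preserves $\dv\Theta$, and acts on $W$ through an algebraic group. Vector fields preserving $\mathfrak m$ and $C$ lift to the minimal resolution, so the Lie algebra of this group is the image of $\Theta$. But $v\in\Theta$ acts by $u\mapsto\dv(uv)$, which is zero on $W$. So the group acting on $W$ is finite.

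Finally, let $u$ range over the units in a linear complement to $\mathfrak m^k$. The forms $u^m\omega$ give a family over an irreducible variety. Its image in $M$ is the set in question, and the above description of the fibers gives the dimension.
\end{proof}
\end{proposition}

\begin{theorem}\label{leaf} In either case of Theorem \ref{rat}, the points of $M$ with a given underlying pair $(V,C)$ form an irreducible constructible subset of codimension $h^1(S)$.
\begin{proof} As $H^1(\OO)=0$, there is an exact sequence
$$0\rightarrow W\rightarrow\HH^1(\G)\rightarrow H^1(S)\rightarrow 0.$$
Rational Gorenstein singularities are log canonical, so the case $m=1$, $C=\emptyset$ does not occur. Hence every $\HH^2(\gr_s\G)$ vanishes. Together with Proposition \ref{van}, this shows that $\dim\HH^1(\G)$ is the left side of the formula in Proposition \ref{nu}. So $\dim\HH^1(\G)=\nu-\epsilon=\dim M$. Now apply Proposition \ref{moser}.
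\end{proof}
\end{theorem}

\begin{remark} In case $(1)$, the difference $h^1(-(K_X+E))-h^1(S_X)$ is thus the number of moduli of volume forms on $V$. By the equality statement proved in \cite{bpss} and \cite{ps}, the weighted homogeneous singularities are exactly those which occupy a single point of $M$. At the other extreme, a taut singularity fills all of $M$. This accounts for the observation in \cite{wnum} that a taut singularity may have a large second plurigenus.
\end{remark}

\begin{thebibliography}{99}
\bibitem{alp} J. Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier 63 (2013), 2349--2402.
\bibitem{arn} V. I. Arnold, \emph{Poisson structures on the plane and other powers of volume forms}, J. Soviet Math. 47 (1989), 2509--2516.
\bibitem{art} M. Artin, \emph{Algebraization of formal moduli II. Existence of modifications}, Ann. of Math. 91 (1970), 88--135.
\bibitem{bpss} M. Beke, H. Park, D. Shin and A. Stipsicz, \emph{Normal complex surface singularities with rational homology disk smoothings}, arXiv:2610.20991.
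\bibitem{dol} I. Dolgachev, \emph{On the link space of a Gorenstein quasihomogeneous surface singularity}, Math. Ann. 265 (1983), 529--540.
\bibitem{ev} H. Esnault and E. Viehweg, \emph{Lectures on vanishing theorems}, DMV Seminar 20, Birkh\"auser, 1992.
\bibitem{gr} H. Grauert, \emph{\"Uber Modifikationen und exzeptionelle analytische Mengen}, Math. Ann. 146 (1962), 331--368.
\bibitem{ghp} G.-M. Greuel, C. Hertling and G. Pfister, \emph{Moduli spaces of semiquasihomogeneous singularities with fixed principal part}, J. Algebraic Geom. 6 (1997), 169--199.
\bibitem{her} C. Hertling, \emph{Frobenius manifolds and moduli spaces for singularities}, Cambridge Tracts in Math. 151, 2002.
\bibitem{lp} O. A. Laudal and G. Pfister, \emph{Local moduli and singularities}, Lecture Notes in Math. 1310, Springer, 1988.
\bibitem{lauf} H. Laufer, \emph{Deformations of resolutions of two-dimensional singularities}, Rice Univ. Studies 59 (1973), 53--96.
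\bibitem{taut} H. Laufer, \emph{Taut two-dimensional singularities}, Math. Ann. 205 (1973), 131--164.
\bibitem{ols} M. Olsson, \emph{Deformation theory of representable morphisms of algebraic stacks}, Math. Z. 253 (2006), 25--62.
\bibitem{ps} H. Park and D. Shin, \emph{Positivity of Wahl defects and specialization of reflexive powers of the canonical sheaf}, arXiv:2610.21092.
\bibitem{pp} P. Popescu-Pampu, \emph{Numerically Gorenstein surface singularities are homeomorphic to Gorenstein ones}, Duke Math. J. 159 (2011), 539--559.
\bibitem{var} A. N. Varchenko, \emph{Local classification of volume forms in the presence of a hypersurface}, Funct. Anal. Appl. 19 (1985), 269--276.
\bibitem{wes} J. Wahl, \emph{Equisingular deformations of normal surface singularities, I}, Ann. of Math. 104 (1976), 325--356.
\bibitem{w85} J. Wahl, \emph{A characterization of quasi-homogeneous Gorenstein surface singularities}, Compositio Math. 55 (1985), 269--288.
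\bibitem{wmu} J. Wahl, \emph{Milnor and Tjurina numbers for smoothings of surface singularities}, Algebr. Geom. 2 (2015), 315--331.
\bibitem{wnum} J. Wahl, \emph{The number of equisingular moduli of a rational surface singularity}, Methods Appl. Anal. 24 (2017), 125--153.
\end{thebibliography}

\end{document}
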